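\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{remark}
\newtheorem{exem}[theo]{Example}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\inter}{\operatorname{int}}

\title{Inverse limit stable maps and the minimal entropy of a homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every continuous self-map of a closed simply connected manifold is homotopic to smooth, inverse limit stable endomorphisms whose entropy is arbitrarily close to the logarithm of its spectral radius on homology. Hence the lower bound conjectured by Shub and proved by Yomdin is the exact infimum of the entropy of $C^\infty$ maps, in every homotopy class and in every dimension. In dimension at least six, the same holds for structurally stable diffeomorphisms in every isotopy class. The main ingredient is algebraic: every integer matrix is a quotient of two integer matrices whose absolute values have almost the same spectral radius as it has, or spectral radius close to one.
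\end{abstract}

\section{Introduction}

An \emph{endomorphism} of a closed manifold $M$ is a $C^1$ map from $M$ to itself. In many homotopy classes all endomorphisms have critical points, and the critical set does not keep its topology under $C^1$ perturbation. Berger and Rovella \cite{BR} argued that the appropriate notion of stability for such maps is that of the space of full orbits, called \emph{inverse limit stability}. They conjectured that it is characterized by axiom A and a strong transversality condition, whatever the singularities are. Berger and Kocsard \cite{BK} proved that these two conditions are sufficient.

Once stable systems can be recognized, two questions arise. Does every homotopy class contain one? If so, how simple can its dynamics be?

For diffeomorphisms and isotopy classes, the first question was answered by Smale \cite{Sm73} and Shub \cite{Sh72}. The second one led Shub \cite{Sh74} to his entropy conjecture: the topological entropy is at least the logarithm of the spectral radius on homology. Yomdin \cite{Yo} proved this inequality for all $C^\infty$ maps.

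Upper bounds go back to Shub and Sullivan \cite{SS}. On a simply connected manifold of dimension at least six, they realize any integer matrices representing a diffeomorphism on chains by an isotopic, structurally stable diffeomorphism. Its entropy is computed from the \emph{absolute values} of these matrices, so the cancellations which take place in homology are lost. This loss cannot always be avoided. Franks and Shub \cite{FS} found an obstruction to reaching entropy zero when all the eigenvalues are roots of unity, and Lenstra \cite{Le} showed that the obstruction group is nontrivial. To our knowledge, it was not known whether the loss can always be made small.

We show that it can. This determines the infimum of the entropy in every homotopy class of a simply connected manifold, and shows that it is approached by stable maps. Since critical points are allowed, no Whitney trick is needed, and there is no restriction on the dimension.

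\section{Statement of the main results}

Throughout, $M$ is a closed connected smooth manifold of dimension $d$. We first recall the definitions of \cite{BR}. The \emph{inverse limit} of an endomorphism $f$ is the set of its full orbits $(x_i)_{i\in\Z}$. It is a compact subset of $M^\Z$, on which the shift acts.

\begin{defi}
The endomorphism $f$ is \emph{inverse limit stable} if the shift on the inverse limit of any $C^1$-close endomorphism is conjugate to that of $f$, by a homeomorphism close to the inclusion in $M^\Z$.
\end{defi}

A compact invariant set is \emph{hyperbolic} if it carries a continuous subbundle $E^s$ of $TM$ which $Df$ sends into itself and uniformly contracts, and such that $Df$ is invertible and uniformly expanding on $TM/E^s$. Its points have local stable manifolds, and its full orbits have local unstable manifolds. The map $f$ satisfies \emph{axiom A} if its nonwandering set is hyperbolic and is the closure of the periodic points. It satisfies moreover the \emph{strong transversality condition} if the restriction of each $f^n$, $n\ge0$, to each local unstable manifold of this set is transverse to each of its local stable manifolds. We use the following result.

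\begin{theo}[Berger--Kocsard \cite{BK}]\label{BK}
An endomorphism which satisfies axiom A and the strong transversality condition is inverse limit stable.
\end{theo}

Our first theorem is the non-invertible counterpart of \cite{Sm73,Sh72}.

\begin{theo}\label{th1}
Every continuous map $h:M\to M$ is a uniform limit of inverse limit stable $C^\infty$ endomorphisms. In particular, every homotopy class contains such an endomorphism.
\end{theo}

Let $\rho(h)\ge1$ be the spectral radius of the action of $h$ on $H_*(M;\R)$. Yomdin's theorem \cite{Yo} states that $\htop(f)\ge\log\rho(f)$ for every $C^\infty$ map $f$. The main result is a converse.

\begin{theo}\label{th2}
Let $M$ be simply connected, let $h:M\to M$ be continuous and let $\epsilon>0$. Then $h$ is homotopic to a $C^\infty$ endomorphism $f$ which satisfies axiom A and the strong transversality condition, hence is inverse limit stable, and such that
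\[
\log\rho(h)\le\htop(f)<\log\rho(h)+\epsilon .
\]
In particular,
\[
\inf\{\htop(f):\ f\in C^\infty(M,M)\text{ homotopic to }h\}=\log\rho(h).
\]
\end{theo}

\begin{theo}\label{th3}
Let $h$ be a diffeomorphism of a simply connected manifold $M$ of dimension $d\ge6$, and let $\epsilon>0$. Then $h$ is isotopic to a structurally stable $C^\infty$ diffeomorphism $f$ such that $\htop(f)<\log\rho(h)+\epsilon$.
\end{theo}

Both theorems rest on a statement about integer matrices. We write $r(A)$ for the spectral radius of a matrix $A$, and $|A|$ for the matrix of the absolute values of its entries.

\begin{defi}\label{deflat}
Fix a real number $\kappa>1$. A \emph{lattice} is a $\Z[s]$-module which is free of finite rank over $\Z$, and on which all the eigenvalues of $s$ have modulus less than $\kappa$. It is \emph{small} if, in some $\Z$-basis, the matrix $A$ of $s$ satisfies $r(|A|)<\kappa$.
\end{defi}

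An extension of a small lattice by a small lattice is small, since its matrix is block triangular. The dual of a small lattice is small.

\begin{theo}\label{th4}
For every $\kappa>1$ and every lattice $H$, there is an exact sequence of $\Z[s]$-modules
\[
0\to S_1\to S_0\to H\to0
\]
in which $S_0$ and $S_1$ are small lattices.
\end{theo}

Resolutions of this kind, by extensions of permutation modules, are those studied in \cite{SS,FS}, where they do not always exist. Theorem \ref{th4} shows that the obstruction disappears as soon as some positive entropy is allowed, however little.

The fundamental group can force more entropy than homology does, as for the pseudo-Anosov classes which act trivially on homology \cite{Th}. We do not determine the infimum for manifolds which are not simply connected. We expect that stable maps still approach it.

\begin{conj}
In every homotopy class of self-maps of a closed manifold, the infimum of the entropy of $C^\infty$ maps equals that of inverse limit stable $C^\infty$ maps.
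\end{conj}

\subsection{Applications of Theorems \ref{th2} and \ref{th3}}

\begin{exem}[Classes without Morse--Smale diffeomorphisms]
By \cite{FS,Le}, there are isotopy classes on simply connected manifolds of high dimension which satisfy $\rho=1$ and contain no Morse--Smale diffeomorphism. Every structurally stable diffeomorphism in such a class has positive entropy. By Theorem \ref{th3} this entropy can be arbitrarily small. In particular, one cannot replace the inequality of Theorem \ref{th3} by the equality $\htop(f)=\log\rho(h)$.
\end{exem}

\begin{exem}[Four-manifolds]
Theorem \ref{th2} applies to every self-map of a simply connected $4$-manifold, such as a K3 surface. The class need not contain a diffeomorphism. When it does not, the stable maps that we obtain have persistent critical points, since a local diffeomorphism of $M$ is invertible.
\end{exem}

\begin{exem}[Iterates]
On a simply connected manifold, the infimum of the entropy of $C^\infty$ maps in the class of $h^n$ is $n$ times the infimum in the class of $h$. Nothing is gained by deforming an iterate, although this allows many more cancellations.
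\end{exem}

\section{Proof of Theorem \ref{th1}}

We adapt the fitted diffeomorphisms of \cite{Sm73,SS} to maps with critical points.

A \emph{Morse model} is a Morse function $\psi$ on $M$ together with a Morse--Smale flow $\varphi^t$, along whose nonconstant orbits $\psi$ decreases, with the following normal form. Each critical point $q$ of index $k$ has a chart $\{(u,v)\in\R^k\times\R^{d-k}:|u|,|v|\le\eta\}$ in which
\[
\psi=k-|u|^2+|v|^2,\qquad \varphi^t(u,v)=(e^tu,e^{-t}v).
\]
The charts are disjoint and $\eta$ is small. We put $N_k=\{\psi\le k+\frac12\}$. This set is obtained from $N_{k-1}$ by attaching $k$-handles. Their cores and cocores are the parts of the manifolds $W^u(q)$ and $W^s(q)$ lying in $N_k\setminus\inter N_{k-1}$. Every handle decomposition ordered by index comes from a Morse model, after a small isotopy of the attaching maps.

A smooth map $g:M\to M$ is \emph{transverse} if $g|W^u(p)$ is transverse to $W^s(q)$ for all critical points $p,q$. Transverse maps are dense, by Thom's theorem. For $p$ and $q$ of the same index $k$, we put
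\[
G_k(q,p)=\#\big(W^u(p)\cap g^{-1}(W^s(q))\big).
\]

\begin{prop}\label{fit}
If $g$ is transverse, the numbers $G_k(q,p)$ are finite. For $a$ large, and then $b$ large, the map $f=\varphi^b\circ g\circ\varphi^a$ satisfies axiom A and the strong transversality condition, and
\[
\htop(f)\le\max_k\log r(G_k).
\]
\end{prop}

\begin{proof}
\emph{Preparation.} Let $K_k$ and $O_k$ be the unions of the unstable and of the stable manifolds of the critical points of index at most $k$. The set $K_k=\bigcap_t\varphi^t(N_k)$ is compact and $O_k=\bigcup_t\varphi^t(\inter N_k)$ is open. Transversality and a count of dimensions give $g(K_k)\subset O_k$. Thus
\[
Z_k=\{y\in K_k:\ g(y)\notin O_{k-1}\}
\]
is compact and disjoint from $K_{k-1}$. It is the union of the sets counted by $G_k$. By transversality it is discrete, hence finite.

Replacing $g$ by $\varphi^a\circ g\circ\varphi^a$ changes neither transversality nor $G_k$. So, taking $a$ large, we may assume that $g(N_k)\subset\inter N_k$ for all $k$ and that, in the charts of the critical points of index $k$,
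\[
Z_k\subset\{v=0,\ |u|<\eta/2\},\qquad g(Z_k)\subset\{u=0,\ |v|<\eta/2\}.
\]
We have to study $f=\varphi^\tau\circ g$ for $\tau$ large.

\medskip
\emph{The chain recurrent set.} Since $f(N_k)\subset\inter N_k$, the chain recurrent set $R$ of $f$ is the disjoint union of the compact sets $R_k=R\cap(N_k\setminus N_{k-1})$, and $f(R_k)=R_k$. A point $y\in R_k$ lies in $\varphi^\tau(N_k)$, and $\varphi^\tau(g(y))\notin N_{k-1}$. Hence $R_k$ accumulates only on $Z_k$ as $\tau\to\infty$. We fix small disjoint balls around the points of $Z_k$, contained in $\{|u|<\eta/2\}$ and sent by $g$ into $\{|v|<\eta/2\}$. For $\tau$ large they cover $R_k$.

For $y\in R_k$, the flow line from $g(y)$ to $f(y)$ stays in one chart. Otherwise it would reach a point where $|u|=\eta$ and $\psi\le k-3\eta^2/4$, whereas $\psi(f(y))>k-\eta^2/4$. So near $y$ we have
\[
f=\Delta\circ g,\qquad\Delta(u,v)=(e^\tau u,e^{-\tau}v).
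\]
Consider the graph whose vertices are the critical points of index $k$, with an edge from $p$ to $q$ for each point of $W^u(p)\cap g^{-1}(W^s(q))$. Its matrix is $G_k$. By the above, the balls visited by an orbit of $R_k$ form a path in this graph, which we call its itinerary.

\medskip
\emph{Axiom A and entropy.} At the points of $Z_k$, the block $\partial_u(u\circ g)$ is invertible, by transversality. Choose the balls small enough, and then $\gamma>0$ small, and put $\mathcal C=\{|\dot v|\le\gamma|\dot u|\}$. There is $c>0$ such that the $u$-component of $Lw$ has norm at least $c|w|$, for every $w\in\mathcal C$ and every matrix $L$ in the convex hull of the values of $Dg$ on one of the balls. For $\tau$ large, it follows that:
\begin{itemize}
\item $\Delta L$ sends $\mathcal C$ into $\{|\dot v|\le\frac\gamma2|\dot u|\}$, and at least doubles the norms of its vectors;
\item if $\Delta Lw\notin\mathcal C$, then $|\Delta Lw|\le(1+\gamma^{-1})e^{-\tau}|Lw|\le|w|/2$.
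\end{itemize}
By the cone criterion, $R_k$ is hyperbolic. Each point of $R$ lies on arbitrarily fine periodic pseudo-orbits contained in $R$, and these are shadowed by periodic orbits. Hence $R$ is the closure of the periodic points, and $f$ satisfies axiom A.

The differences between two full orbits of $R_k$ with the same itinerary form a bounded sequence satisfying $w_{n+1}=\Delta L_nw_n$, with $L_n$ as above. By the first item no $w_n$ lies in $\mathcal C\setminus\{0\}$, and then by the second item all the $w_n$ vanish. So the inverse limit of $f|R_k$ embeds in the shift on the paths of the graph. As $\htop(f)=\htop(f|R)$, the bound on the entropy follows.

\medskip
\emph{Strong transversality.} We use covectors, in the spirit of \cite{Ma}. Suppose that the condition fails at a point $y_0$ of a local unstable manifold, with $y_n=f^n(y_0)$ in a local stable manifold. Complete $y_0$ to a full orbit $(y_i)$ whose past lies in local unstable manifolds. Some covector $\xi_n\ne0$ at $y_n$ vanishes on the tangent space of the stable manifold and on the image of that of the unstable manifold. It extends to a sequence
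\begin{equation}\label{cov}
\xi_i=\xi_{i+1}\circ D_{y_i}f,\qquad i\in\Z,
\end{equation}
which is bounded. Indeed, in the future $Df$ is invertible and expanding modulo the stable manifolds, and in the past it is contracting modulo the unstable manifolds.

So it suffices to show that, for $\tau$ large, (\ref{cov}) has no bounded nonzero solution along any full orbit. Assume that such solutions exist for a sequence $\tau\to\infty$. Transport each $\xi_{i+1}$ by the flow along the line from $g(y_i)$ to $y_{i+1}$. Normalize the solution so that the supremum of the norms of all these covectors is $1$, and mark a place where the norm is at least $1/2$. After extraction there are two cases.

If the flow times from the marked place to both ends of its line tend to infinity, the limit is a nonzero covector which stays bounded along a full orbit of the flow. It vanishes on the tangent spaces of the stable and unstable manifolds through its base point. This contradicts the Morse--Smale property.

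Otherwise, the limit gives a point $y$ and covectors $\xi^+$ at $g(y)$ and $\xi^-=\xi^+\circ D_yg$ at $y$, not both zero. The first stays bounded under the forward flow, and the second under the backward flow. Thus $\xi^+$ vanishes on the tangent space of the stable manifold through $g(y)$, and on the image by $D_yg$ of the tangent space of the unstable manifold through $y$. Since $g$ is transverse, $\xi^+=0$ and so $\xi^-=0$. This is a contradiction.
\end{proof}

To prove Theorem \ref{th1}, take the handle decomposition associated with a smooth triangulation of small mesh. The handle of a simplex is attached only to handles of its faces. So each orbit of the corresponding flow stays near one simplex, and the maps $\varphi^t$, $t\ge0$, are uniformly close to the identity. Let $g$ be a transverse map close to $h$. The map $f$ of Proposition \ref{fit} is close to $h$, and it is inverse limit stable by Theorem \ref{BK}. \qed

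\section{Proof of Theorems \ref{th2} and \ref{th3}}

Put $\kappa=e^\epsilon\rho(h)$, so that $\kappa>1$. In this section we assume Theorem \ref{th4}, which is proved in Section \ref{secalg}.

\subsection{Chain complexes}

All our complexes consist of free abelian groups of finite rank. Let $C$ be a complex concentrated in degrees $m\le k\le n$. A \emph{stabilization} of $C$ is a complex isomorphic to the direct sum of $C$ and of finitely many complexes $\Z\xrightarrow{1}\Z$, placed in consecutive degrees between $m$ and $n$. A chain endomorphism of $C$ is extended by zero on the new summands.

\begin{prop}\label{chain}
Let $m<n$, and let $E^0$ be a chain endomorphism of $C$ whose action on $H_*(C;\R)$ has spectral radius less than $\kappa$. Then some stabilization of $C$ has bases, and a chain endomorphism $E$ homotopic to $E^0$, such that $r(|E_k|)<\kappa$ for every $k$.
\end{prop}

\begin{proof}
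We first turn the groups $C_k$ into lattices. Let $Z_k$ and $B_k$ denote the cycles and the boundaries, and choose splittings $C_k=Z_k\oplus B_{k-1}$. Let $s$ act on $H_k=Z_k/B_k$ through $E^0$.

The group $H_k$ is killed by a monic polynomial $F\in\Z[s]$ whose roots have modulus less than $\kappa$. One can take the characteristic polynomial on $H_k\otimes\R$ times a polynomial $s^a(s^b-1)$ which kills the finite torsion subgroup. For $k<n$, the projection $Z_k\to H_k$ extends to a morphism of $\Z[s]$-modules $Z_k\otimes\Z[s]/(F)\to H_k$. As an abelian group, its source is $Z_k\oplus Y$ for some free group $Y$ sent to zero, and its kernel is $B_k\oplus Y$. So after adding the complex $Y\xrightarrow{1}Y$ in degrees $k+1$ and $k$, we may assume that $Z_k$ is a lattice and that $Z_k\to H_k$ commutes with $s$. Then $B_k$ is a sublattice. In top degree, $Z_n=H_n$ is already a lattice.

These actions of $s$ define a chain endomorphism $E^1$, block diagonal for the splittings, with the same action on homology as $E^0$. The difference $E^0-E^1$ sends $Z_k$ into $B_k$. This restriction, seen as a map $C_k\to C_{k+1}$, is a homotopy from $E^0-E^1$ to a chain map $N$ which vanishes on the cycles. Then $\partial N=N\partial=0$, so $N$ sends $C_k$ into $Z_k$. Thus $E^1+N$ is homotopic to $E^0$ and block triangular. Letting $s$ act by $E^1+N$, we obtain a complex of lattices.

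We now make these lattices small, from the top down. Theorem \ref{th4}, applied to the dual of $C_n$, gives an exact sequence $0\to C_n\to S\to S'\to0$ with $S$ and $S'$ small. We replace $C_n$ by $S$, and $C_{n-1}$ by the amalgamated sum of $C_{n-1}$ and $S$ over $C_n$. The latter is an extension of $S'$ by $C_{n-1}$, hence a lattice. The old complex is a subcomplex of the new one, with quotient $S'\xrightarrow{1}S'$.

Suppose that $m\le k<n$ and that the terms of degree greater than $k$ are small. Write $C_k=S_0/S_1$ with $S_0$ and $S_1$ small. We replace $C_k$ by $S_0$, and $C_{k+1}$ by the fiber product $C_{k+1}\times_{C_k}S_0$, which receives $C_{k+2}$ through $(\partial,0)$. This fiber product is an extension of $C_{k+1}$ by $S_1$, so it is small. The old complex is the quotient of the new one by $S_1\xrightarrow{1}S_1$.

In both operations the acyclic complex splits off as a complex of abelian groups. So the new complex is a stabilization of the old one, and the action of $s$ is homotopic to the extension by zero of the old action. After the step $k=m$, all the terms are small.
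\end{proof}

\subsection{Choice of the handle decomposition}

We use two classical moves: the creation of a cancelling pair of handles, and the slide of a handle over another one of the same index \cite[Ch.~6]{RS}. Assume that $d\ge4$, and start from a decomposition with a single $0$-handle and a single $d$-handle.

In dimension $4$ we cannot expect to remove the $1$-handles, so we cancel them only up to homotopy. The group $\pi_1(N_1)$ is free, with one generator $x_i$ for each $1$-handle. As $M$ is simply connected, it is normally generated by the attaching words of the $2$-handles. For each $i$, we create a cancelling pair of indices $2$ and $3$, and slide the new $2$-handle over the old ones. A slide along a suitable band multiplies its word by any prescribed conjugate of an old word or of its inverse. So we can make its word equal to $x_i$. We call these new $2$-handles \emph{auxiliary}. Their union $L$ with $N_1$ is simply connected and acyclic, hence contractible.

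Put $L_1=L$ and $L_k=N_k$ for $k\ge2$. The groups
\[
C_k=H_k(L_k,L_{k-1}),\qquad 2\le k\le d,
\]
form a complex which computes the reduced homology of $M$. It has a basis made of the non-auxiliary handles of index at least $2$. Since $M$ is orientable, the boundary of $C_d=\Z$ is zero. By cellular approximation, $h$ is homotopic to a map $g_0$ which sends $L$ to an interior point of $N_0$ and each $L_k$ into itself. Let $E^0$ be the induced chain map. On $C_d$ it is the multiplication by $\deg h$, and $|\deg h|\le\rho(h)<\kappa$.

We apply Proposition \ref{chain} to the part of $C$ in degrees $2\le k\le d-1$. The stabilization is realized by creating cancelling pairs. The changes of bases are realized by slides and changes of orientation of non-auxiliary handles; in index $d-1$ these are slides of the $1$-handles of the dual decomposition. None of these moves affects $L$.

We fix a Morse model for the resulting decomposition, and keep the notation $L_k$, $C_k$, $g_0$, $E^0$ for it. Now $E^0$ is homotopic to a chain map $E$ such that, in the basis of the handles,
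\begin{equation}\label{smallE}
r(|E_k|)<\kappa,\qquad 2\le k\le d.
\end{equation}

If $d\le3$, then $M$ is a sphere (by Perelman's theorem when $d=3$). We take a model with two critical points, and $L=N_0$. Then (\ref{smallE}) holds with $E=E^0$.

\subsection{Construction of the endomorphism}

\begin{lemm}\label{real}
The map $h$ is homotopic to a map $g$ which sends $L$ to an interior point of $N_0$ and each $L_k$ into itself, and which has the following property. For all non-auxiliary handles $p,q$ of the same index $k\ge2$, exactly $|E_k(q,p)|$ points of the core of $p$ are sent to the cocore of $q$. Near these points, the restriction of $g$ to the core is smooth and transverse to the cocore.
\end{lemm}

\begin{proof}
A handle retracts by deformation onto the union of its core and of its attaching region. So maps and homotopies can be defined on the cores, as for cells. All the $L_k$ are simply connected, and the relative Hurewicz theorem identifies $C_k$ with $\pi_k(L_k,L_{k-1})$.

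We first realize the chain homotopy, as in \cite{Wh}. Write $E-E^0=\partial\delta+\delta\partial$. We construct by induction on $k$ a homotopy $(g_t)$ of $g_0$, stationary on $L$, such that $g_t(L_k)\subset L_{k+1}$ and $g_1(L_k)\subset L_k$. Suppose it is defined on $L_{k-1}$, and extend it over the $k$-handles with values in $L_k$. Then modify it near the end, in a small disk of each core $p$, so that this disk sweeps out the element $\delta(p)$ of $\pi_{k+1}(L_{k+1},L_k)$. The chain homotopy induced by $(g_t)$ is $\delta$, so $g_1$ induces $E$.

Next we proceed again by increasing $k$. The restriction of the map to the core of a $k$-handle $p$ represents $\sum_qE_k(q,p)\,q$ in $\pi_k(L_k,L_{k-1})$. This class is also represented by a map which, for each $q$, sends $|E_k(q,p)|$ disjoint disks diffeomorphically onto the core of $q$, and sends the complement of all these disks into $L_{k-1}$. A homotopy of pairs between the two maps moves the boundary of the core inside $L_{k-1}$. Inserting this motion in a collar of the boundary, we get a homotopy relative to the boundary, with values in $L_k$. It extends to the higher handles preserving the filtration, so it does not change the chain map. As $L_{k-1}$ is disjoint from the cocores of the non-auxiliary $k$-handles, the lemma follows.
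\end{proof}

We compose this map with $\varphi^1$, so that $g(N_k)\subset\inter N_k$ for every $k$, and $g(L)\subset\inter N_0$. We then approximate it by a smooth transverse map, uniformly on $M$ and in the $C^1$ topology on the cores near the points counted in Lemma \ref{real}. The inclusions and the numbers of intersection points persist.

For a critical point $p$ of index $k$, the part of $W^u(p)$ outside the core lies in $N_{k-1}$. So $G_k(q,p)$ is the number of points of the core of $p$ which are sent to the cocore of $q$. Therefore $G_0=(1)$, $G_1=0$, and $G_k=|E_k|$ for $k\ge3$. In $G_2$, the columns of the auxiliary handles vanish, and the block of the other handles is $|E_2|$. By (\ref{smallE}), $r(G_k)<\kappa$ for every $k$.

Proposition \ref{fit} now gives a smooth map $f$ homotopic to $h$, which satisfies axiom A and the strong transversality condition, with $\htop(f)<\log\kappa=\log\rho(h)+\epsilon$. Theorem \ref{BK} gives its stability, and Yomdin's theorem gives the lower bound. This proves Theorem \ref{th2}. \qed

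\subsection{Diffeomorphisms}

Here the geometric step is known. We use it in the following form.

\begin{theo}[Shub--Sullivan \cite{SS}]\label{SS}
Let $h$ be a diffeomorphism of a closed simply connected manifold of dimension $d\ge6$. Consider a handle decomposition with one handle of index $0$, one of index $d$, and none of index $1$ or $d-1$. Let $E$ be an endomorphism of its chain complex which is chain homotopic to the one induced by $h$. Then $h$ is isotopic to a structurally stable $C^\infty$ diffeomorphism of entropy $\max_k\log r(|E_k|)$.
\end{theo}

Such a decomposition exists by Smale's theorem \cite{Sm62}. We apply Proposition \ref{chain} to its complex in degrees $2\le k\le d-2$. The stabilization and the bases are realized by moves involving only handles of these indices. In degrees $0$ and $d$ the matrices are $(\pm1)$. Theorem \ref{th3} then follows from Theorem \ref{SS}. \qed

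\section{Proof of Theorem \ref{th4}}\label{secalg}

Call a lattice \emph{good} if it is the quotient of a small lattice by a small sublattice. We show first that goodness propagates through exact sequences, then that cyclic lattices are good, and finally that goodness is invariant under passage to finite index.

\subsection{Polynomials}

Let $\mathcal B$ be the Banach algebra of the real power series in $t$ for which
\[
\Big\|\sum a_it^i\Big\|=\sum|a_i|\kappa^{-i}
\]
is finite. A polynomial $P\in1+t\Z[t]$ is \emph{admissible} if it has no zero in the disk $|t|\le1/\kappa$. In this case $1/P$ belongs to $\mathcal B$ and has integer coefficients. For $n\ge\deg P$, the polynomial $s^nP(1/s)$ is monic and
\[
H_{P,n}=\Z[s]/\big(s^nP(1/s)\big)
\]
is a lattice. Every lattice of the form $\Z[s]/(F)$, with $F$ monic, is obtained in this way.

\begin{lemm}\label{near1}
If $P\in1+t\Z[t]$ and $\|P-1\|<1$, then $P$ is admissible and $H_{P,n}$ is small.
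\end{lemm}

\begin{proof}
Admissibility is clear. Write $P=1-\sum a_it^i$. In the basis $1,s,\dots,s^{n-1}$, the absolute value of the matrix of $s$ is the companion matrix of $s^n-\sum|a_i|s^{n-i}$. This polynomial has no root of modulus at least $\kappa$, because $\sum|a_i|\kappa^{-i}<1$.
\end{proof}

Note also that $\Z[s]/(s^n)$ and $\Z[s]/(s^n-1)$ are small, as $\kappa>1$.

\subsection{Exact sequences}

\begin{lemm}\label{lift}
Let $0\to K\to X\to Q\to0$ and $0\to T'\to T\to K\to0$ be exact sequences of lattices. There is a lattice $Y$ with exact sequences
\[
0\to T\to Y\to Q\to0,\qquad 0\to T'\to Y\to X\to0.
\]
\end{lemm}

\begin{proof}
As an abelian group $X=K\oplus Q$, and $s$ acts by a triangular matrix whose corner is a homomorphism $Q\to K$. Lift the corner to a homomorphism $Q\to T$, and use it to define the action of $s$ on $Y=T\oplus Q$.
\end{proof}

The next lemma uses the periodicity of resolutions given by matrix factorizations \cite{Ei}.

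\begin{lemm}\label{compl}
For every lattice $H$ there are a small lattice $S$, a lattice $H^\perp$ and exact sequences
\[
0\to H\to S\to H^\perp\to0,\qquad 0\to H^\perp\to S\to H\to0.
\]
\end{lemm}

\begin{proof}
Let $A$ be the matrix of $s$ on $H=\Z^l$. The polynomial $P=\det(I-tA)$ is admissible. If $W$ is a long enough truncation of $1/P$, then $\|PW-1\|<1$. By Lemma \ref{near1}, the characteristic polynomial of $A$ has a monic multiple $F$ such that $\Z[s]/(F)$ is small. As $F(A)=0$, we have
\[
F(s)\,I=(sI-A)\,G(s)=G(s)\,(sI-A)
\]
for a monic matrix polynomial $G$. For monic matrix polynomials $U$ and $V$ acting on $\Z[s]^l$, multiplication by $U$ induces an exact sequence
\[
0\to\operatorname{coker}V\to\operatorname{coker}UV\to\operatorname{coker}U\to0.
\]
We have $\operatorname{coker}(sI-A)=H$. So we can take $S=(\Z[s]/(F))^l$ and $H^\perp=\operatorname{coker}G$.
\end{proof}

\begin{prop}\label{twothree}
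Let $0\to H'\to H\to H''\to0$ be an exact sequence of lattices. If two of them are good, so is the third.
\end{prop}

\begin{proof}
Suppose that $H'=S_0'/S_1'$ and $H''=S_0''/S_1''$ are good, with $S_i'$ and $S_i''$ small. The fiber product $X=H\times_{H''}S_0''$ is an extension of $S_0''$ by $H'$, and it maps onto $H$ with kernel $S_1''$. Lemma \ref{lift} gives an extension $Y$ of $S_0''$ by $S_0'$ which maps onto $X$ with kernel $S_1'$. Then $Y$ is small. The kernel of $Y\to H$ is an extension of $S_1''$ by $S_1'$, so it is small too. Hence $H$ is good.

Suppose that $H'=S_0'/S_1'$ and $H$ are good. Lemma \ref{lift} gives exact sequences $0\to S_0'\to Y\to H''\to0$ and $0\to S_1'\to Y\to H\to0$. By the first case, $Y=T_0/T_1$ with $T_0$ and $T_1$ small. The kernel of $T_0\to H''$ is an extension of $S_0'$ by $T_1$, so it is small. Hence $H''$ is good.

Suppose finally that $H$ and $H''$ are good. Apply Lemma \ref{compl} to $H'$, and let $Y$ be the amalgamated sum of $H$ and $S$ over $H'$. There are exact sequences
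\[
0\to S\to Y\to H''\to0,\qquad 0\to H\to Y\to H'^{\perp}\to0.
\]
By the first case $Y$ is good. By the second case $H'^\perp$ is good, and then so is $H'=S/H'^\perp$.
\end{proof}

\subsection{Cyclic lattices}

We expand polynomials as products of factors $1-t^n$, as one does for dynamical zeta functions. Such expansions are also used in the realization of spectra by nonnegative integer matrices \cite{KOR}.

\begin{prop}\label{cyclic}
For every admissible $P$, the lattices $H_{P,n}$ are good.
\end{prop}

\begin{proof}
For monic $F_1$ and $F_2$, the module $\Z[s]/(F_1F_2)$ is an extension of $\Z[s]/(F_1)$ by $\Z[s]/(F_2)$. By Proposition \ref{twothree}, the goodness of $H_{P,n}$ does not depend on $n$, so we may speak of good polynomials $P$. Moreover, if two of the admissible polynomials $P_1$, $P_2$, $P_1P_2$ are good, so is the third. The polynomials $1-t^n$ are good, hence so are their products.

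Write $P=\prod_{i=1}^l(1-\lambda_it)$ and $\mu=\max(1,|\lambda_1|,\dots,|\lambda_l|)$, so that $\mu<\kappa$. As a formal series,
\[
P=\prod_{n\ge1}(1-t^n)^{c_n}
\]
for unique integers $c_n$. Taking logarithms gives $\sum_i\lambda_i^m=\sum_{n|m}nc_n$. By M\"obius inversion, $|c_n|\le l\mu^n$. Thus $\sum_n|c_n|\,\|\log(1-t^n)\|$ is finite, and for $N$ large the product
\[
R=\prod_{n>N}(1-t^n)^{c_n}
\]
converges in $\mathcal B$ and satisfies $\|R-1\|<1$.

Separating the positive and negative exponents $c_n$ with $n\le N$, we obtain $PQ_-=RQ_+$, where $Q_-$ and $Q_+$ are finite products of polynomials $1-t^n$. Let $W$ be a truncation of the integer series $1/Q_+$. As its length grows, $Q_+W$ tends to $1$ and $PQ_-W$ tends to $R$ in $\mathcal B$. So for a long truncation, both polynomials are admissible and good, by Lemma \ref{near1}. In particular $W$ is admissible. Since $Q_+$ and $Q_+W$ are good, so is $W$. Since $Q_-W$ and $PQ_-W$ are good, so is $P$.
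\end{proof}

\subsection{Sublattices of finite index}

This is the step which removes the arithmetic obstruction of \cite{FS,Le}.

\begin{prop}\label{finite}
Let $H'\subset H$ be lattices with $H/H'$ finite. Then $H$ is good if and only if $H'$ is good.
\end{prop}

\begin{proof}
Using a composition series, we may assume that $H/H'$ is a simple module $\Z[s]/(p,q)$, where $p$ is a prime number and $q$ is monic and irreducible modulo $p$.

It suffices to find good lattices $J\subset I$ with $I/J\cong H/H'$. Indeed, the fiber product $X$ of $H$ and $I$ over this common quotient lies in exact sequences
\[
0\to H'\to X\to I\to0,\qquad 0\to J\to X\to H\to0.
\]
By Proposition \ref{twothree}, each of $H$ and $H'$ is then good if and only if $X$ is.

If $q\equiv s$ modulo $p$, we take $I=\Z[s]/(s)$ and $J=pI$. This proves the proposition when all the composition factors of $H/H'$ are equal to $\Z[s]/(p,s)$.

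In the general case, put $q^*(t)=t^{\deg q}q(1/t)$. Choosing the exponents one after the other, we find $c_n\in\{0,\dots,p-1\}$ such that
\[
\Phi=\prod_{n\ge1}(1-t^n)^{c_n}\equiv q^*\pmod p .
\]
The exponents are bounded, so the integer series $\Phi$ defines a holomorphic function without zeros on the open unit disk. Its truncations converge uniformly on the disk $|t|\le1/\kappa$. Hence for $n$ large, its truncation $P$ in degrees at most $n$ is admissible, and it is still congruent to $q^*$ modulo $p$. With $m=n-\deg q$, this means that
\[
s^nP(1/s)\equiv s^mq\pmod p .
\]

The lattice $I=H_{P,n}$ is good by Proposition \ref{cyclic}, and so is $pI\cong I$. Let $J=pI+qI$. Then $I/J\cong\Z[s]/(p,q)$ and $J/pI\cong\Z[s]/(p,s^m)$. All the composition factors of the last module are equal to $\Z[s]/(p,s)$. By the case already treated, $J$ is good.
\end{proof}

We can now conclude. Let $H$ be a lattice. The $\mathbb Q[s]$-module $H\otimes\mathbb Q$ is a direct sum of cyclic modules, whose generators can be chosen in $H$. They generate a sublattice of finite index, which is a direct sum of lattices $\Z[s]/(F_i)$ with $F_i$ monic. This sublattice is good by Proposition \ref{cyclic}, and so $H$ is good by Proposition \ref{finite}. This proves Theorem \ref{th4}. \qed

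\end{document}
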